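\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defin}{Definition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\G}{{\mathfrak G}}
\newcommand{\Res}{\mathop{\rm Res}\nolimits}
\newcommand{\sgn}{\mathop{\rm sign}}

\begin{document}

\title[Universality of rigid isotopy classes]{Universality of rigid isotopy classes of nonsingular real plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finite connected simplicial complex is a homotopy retract of a rigid isotopy class of nonsingular real plane algebraic curves, and of the quotient of this class by the projective group. In particular, these classes can have arbitrary torsion in homology and arbitrarily complicated fundamental groups. The main tool is an a priori estimate, derived from the signs of critical values, that keeps an entire class close to an arrangement of lines.
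\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
The nonsingular real plane curves of degree $d$ fill the complement of the discriminant in a real projective space. The enumeration of the components of this complement is a form of Hilbert's 16th problem. It is complete for $d\le 6$, see \cite{Kh}, \cite{Ni}, and open for $d=7$, see \cite{GJ}. We study the next question: what can the topology of a single component be?

In the known examples of this kind the topology is tame. The components of the complement of the discriminant of a real simple singularity are contractible \cite{Lo}. The space of hyperbolic polynomials is simply connected \cite{Nu}. The isotopy classes of strictly Morse cubic polynomials on $\R^3$ with eight real critical points are homotopy equivalent to $\mbox{SL}(3,\R)$, see \cite{V}. The monodromy groups of real sextics were studied in \cite{It}.

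On the other hand, spaces of line configurations \cite{Mn} and of plane curves with nodes and cusps \cite{Va} are {\em universal}: they can be as complicated as arbitrary varieties. For hypersurfaces of high dimension, the complexity of isotopies was studied in \cite{Na}. These arguments do not apply to nonsingular plane curves, which satisfy no incidence conditions and whose nodal degenerations can be smoothed independently \cite{Br}. We show that universality nevertheless holds for them.

\begin{defin} \rm
A {\em curve} is a nonzero real form in three variables, considered up to a factor. It is {\em nonsingular} if it has no singular points in ${\mathbb C}P^2$. A {\em rigid isotopy class} is a connected component of the space of nonsingular curves of a given degree. A space $X$ is a {\em homotopy retract} of $Z$ if the identity map of $X$ factors through $Z$ up to homotopy. We denote by $\G$ the connected group $\mbox{PGL}(3,\R)$.
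\end{defin}

\begin{theorem}[see \S\ref{final}]
\label{main}
Let $X$ be a finite connected simplicial complex. For infinitely many $d$ there is a rigid isotopy class of curves of degree $d$ that is $\G$-equivariantly homeomorphic to $\G\times Z$, where $X$ is a homotopy retract of $Z$.
\end{theorem}

\begin{corollary}
1. Every finitely presented group is a retract of the fundamental group of a rigid isotopy class. In particular, some such fundamental group has an unsolvable word problem.

2. Any finitely generated abelian groups $B_1,\dots,B_s$ are direct summands of the groups $H_1,\dots,H_s$ of one rigid isotopy class.

3. The quotient of a rigid isotopy class by $\G$ need not be aspherical. \hfill $\Box$
\end{corollary}

We do not prove that $Z$ is homotopy equivalent to $X$, and the degrees that we obtain are very large.

\subsection{Critical values and confinement}
Our argument bears some resemblance to the method of Vassiliev \cite{V}. There an isotopy class is described by discrete data attached to critical values. These data are realized by a chain of surgeries, and an a priori bound shows that the paths under consideration cannot escape from a compact set of parameters. In \cite{V} the bound comes from the Lyashko--Looijenga map, which is a covering in that case. In high degree there is no such covering, and we derive the bound from the signs of the critical values themselves.

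Our curves are smoothings of a line arrangement with double and triple points. Each triple point gives rise to a small oval, so that locally we are inside the pyramid of the singularity $D_4^-$. The Fundamental Lemma of \cite{V} rests on the fact that an affine function cannot have certain combinations of signs at dependent points. We use the same fact for the displacement of a line that passes through three triple points. The signs are chosen so that this displacement is bounded by the {\em square} of the displacement of the preceding lines. Iterating, we confine the whole class. The ovals also provide non-convex inequalities, which cut out a neighborhood of $X$.

Some other ingredients are known. Small ovals at triple points are used in \cite{Or} to construct algebraically unrealizable curves. Repeated squaring is used for point configurations in \cite{GPS}. The relation between connected matroids and bounded cells, which underlies Lemma \ref{stress}, is due to \cite{Cr} and \cite{Za}.

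\subsection{On the structure of the work}
In \S\ref{arr} we construct the arrangement. In \S\ref{fund} we study an oval near a triple point, and in \S\ref{near} we introduce coordinates and local invariants of curves close to the arrangement. In \S\ref{real} we realize a particular collection of these invariants by a family of curves parametrized by $X$. In \S\ref{conf} we prove the a priori estimates, and in \S\ref{final} we deduce Theorem \ref{main}.

\section{The arrangement}
\label{arr}

\subsection{Triangles, motions and stresses}
All our lines $k$ have equations $\ell_k\equiv y-y_k(x)=0$, with distinct slopes $\mu_k$. For three lines put
$$\pi_i=\prod_{j\ne i}(\mu_i-\mu_j),\qquad \lambda_i=-\ell_i/\pi_i,\qquad \Delta=\prod_{i<j}|\mu_i-\mu_j| .$$
Then $\ell_1\ell_2\ell_3=\Delta^2\lambda_1\lambda_2\lambda_3$, and the sum $\lambda_1+\lambda_2+\lambda_3$ is a constant $t$. We call $t$ the {\em size} of the triple. It vanishes if the lines are concurrent. Otherwise all $\lambda_i$ have the sign of $t$ inside their triangle. For a line $k$ through a triple point $p$ with abscissa $x_p$, we write $\pi_{k,p}$ for the corresponding factor.

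A {\em motion} of an arrangement assigns to each line $k$ an affine function $g_k(x)$, its infinitesimal vertical shift. It changes the size at $p$ by
$$t_p(g)=\sum_{k\ni p} g_k(x_p)/\pi_{k,p}.$$
A {\em flex} is a motion with all $t_p(g)=0$. The infinitesimal projective transformations define {\em projective} flexes. A {\em stress} is a collection of numbers $c_p$ with $\sum c_pt_p\equiv 0$. Equivalently, all the functions
\begin{equation}
\label{Rk}
R_k(x)=\sum_{p\in k}\frac{c_p}{\pi_{k,p}\,(x-x_p)}
\end{equation}
are $O(x^{-3})$ at infinity.

The line with {\em label} $a$ is $\ell_a=y+ax+a^3$. The lines $a$ and $b$ meet at $x=-(a^2+ab+b^2)$, and the triple $a,b,c$ has size $-(a+b+c)$. All integer labels below are congruent to $1$ modulo $3$. We also use four {\em extra lines}
$$e_\kappa=y-14\kappa x-800\kappa^3,\qquad \kappa\in\{7,13,19,31\}.$$

\subsection{The core}
Let $N$ be a large integer and $\Lambda_N$ the set of labels $a\equiv1 \pmod 3$ with $|a|\le N$. The {\em core} $S$ consists of the extra lines and the lines with labels in $\Lambda_N$ other than the four labels $-14\kappa$.

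\begin{lemma}
\label{rigid}
Let $N$ be large enough.

1. The core, together with any lines with labels $|a|>N$, has only double and triple points. The triple points on extra lines involve only lines of the core.

2. After deleting at most two lines of $S$, every flex coincides with a projective one on the remaining labelled lines. After deleting at most one line, every flex is projective.
\end{lemma}

\noindent
{\it Proof.} 1. At a common point of two labelled lines, the polynomial $U^3+xU+y$ has three roots $a_i\equiv 1\pmod 3$. The integers $b_i=(a_i+14\kappa)/3$ have sum $14\kappa$, and the point lies on $e_\kappa$ if and only if their product is $72\kappa^3$. If $\kappa$ divides only $b_1$, then $|b_1|\ge\kappa^3$ and $|b_2b_3|\le 72$, which contradicts the value of the sum. Hence $\kappa$ divides all $b_i$, and the quotients are $(6,6,2)$, $(3,3,8)$ or $(-2,-2,18)$.

So $e_\kappa$ contains exactly three such points. They are the intersections of the lines $a$ and $-2a$ for $a=4\kappa,\,-5\kappa,\,-20\kappa$, and no third labelled line passes through them. Three extra lines are not concurrent, because the sum of their numbers $\kappa$ is not zero. The common points of two extra lines do not depend on $N$. This proves statement 1.

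2. Consider the two motions
$$g_a=a^7-\tfrac25a^5(x+3a^2),\qquad g_a=a^9-\tfrac37a^7(x+3a^2)$$
of the labelled lines. They are flexes. Indeed, $\pi_{a,p}=x_p+3a^2$, and for three numbers with zero sum the complete symmetric functions and the power sums satisfy $h_5=\frac25p_5$ and $h_7=\frac37p_7$. Call a flex {\em standard} if it is the sum of a projective one and a combination of these two, with coefficients $A$ and $B$.

To preserve the triple point with the lines $a$ and $-2a$, the line $e_\kappa$ must be shifted there by
$$\tfrac A5\,a^6(23w-18a)+\tfrac B7\,a^8(45w-38a),\qquad w=-14\kappa .$$
These values for $a=4\kappa,-5\kappa,-20\kappa$ fit an affine function of $x=-3a^2$ if and only if their combination with coefficients $125,-128,3$ vanishes. This combination equals $1511654400\,\kappa^7(A+945\kappa^2B)$. Hence any two extra lines force $A=B=0$. In particular, the standard flexes form a space of dimension $10$.

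The flexes of $\Lambda_{N'}$, $N'\ge10$, depend on at most $10$ parameters. Indeed, the lines $1,-2,4,7$ give eight parameters. The line $-5$ is then determined by two triple points, and each of the lines $-8$ and $10$ adds one parameter. Every further label is minus the sum of two labels of smaller absolute value in at least two ways. Thus all flexes of $\Lambda_{N'}$ are standard, and they are determined by the first seven lines. By scaling, the same holds for any multiple of $\Lambda_{N'}$.

Now delete at most six labels from $\Lambda_N$. Take $14$ primes congruent to $1$ modulo $3$ between $N^{0.34}$ and $N^{0.4}$. A label is divisible by at most two of them, so some two, $r$ and $r'$, divide none of the deleted labels. A flex is standard on the multiples of $r$ and on the multiples of $r'$. These two standard flexes agree on the multiples of $rr'$, so they coincide. Every other label is minus the sum of a multiple of $r$ and a multiple of $r'$ from $\Lambda_N$ in at least two ways. Hence the entire flex is standard.

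After deleting two lines of $S$, at least two extra lines keep their three triple points, so $A=B=0$. After deleting one line, each remaining extra line also keeps at least two of these points. \hfill $\Box$

\begin{lemma}
\label{stress}
Let $k_0\in S$, and let $x_0\in\R$ not be the abscissa of a triple point of $S$ on $k_0$. There are a motion $g$ and a stress $c$ of $S$ with the following properties.

1. If $\tilde g$ is obtained from $g$ by adding $1/(x-x_0)$ to $g_{k_0}$, then $c_p\,t_p(\tilde g)>0$ for all triple points $p$ of $S$.

2. $R_k\ne R_l$ at every double point $k\cap l$ of $S$, and $R_k\neq 0$ at the intersection of $k$ with any line with integer label $|a|>N$.
\end{lemma}

\noindent
{\it Proof.} Add $\omega/(x-x_0)$ to $g_{k_0}$, and consider the matroid of the linear forms $t_p$ and $\omega$ in the variables $(g,\omega)$. Fix a line $k$ and contract all $t_p$ with $p\notin k$. If $k\ne k_0$, contract $\omega$ too. By Lemma \ref{rigid}, the remaining forms depend only on the shift of $k$ relative to the other lines. So any three forms $t_p$ with $p\in k$ constitute a circuit, to which $\omega$ must be added if $k=k_0$.

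Every line has at least three triple points. Any two triple points are joined by a chain of lines, since otherwise there would be a non-projective flex. Thus the matroid is connected, and each $t_p$ lies in a circuit with $\omega$, see \cite{Ox}, \S4.1.

For positive weights $d_p$, minimize $\sum d_pt_p^2$ under the condition $\omega=1$. At the minimum, $c_p=d_pt_p$ is a stress. The values $t_p$ there are rational functions of the weights, and none of them vanishes identically. Indeed, take a circuit $\sum z_qt_q=\omega$ containing $t_p$, and let the weights outside it tend to zero. Then $t_p$ tends to a nonzero multiple of $z_p/d_p$. So generic weights give property 1, which is open in $c$.

Property 2 excludes countably many linear subspaces of stresses, and we must check that they are proper. Given a double point $k\cap l$, choose three triple points on $k$ whose other lines are labelled. Some nontrivial combination of their forms does not depend on $g_k$. By Lemma \ref{rigid}, it is a combination of the forms of $S\setminus\{k,l\}$. The resulting stress has $R_l=0$, while $R_k$ is the inverse of a cubic polynomial and so has no zeros. The same stress serves for the second condition. \hfill $\Box$

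\subsection{The upper layers}
\label{upper}
We first choose real {\em limit labels}. A {\em supporting pair} of a label $a$ is a pair of distinct labels close to $-a/2$ with sum $-a$. Every line $k$ outside the core will have three supporting pairs. They meet it at three {\em supporting points} with abscissas $x_1,x_2,x_3$, and we put
$$R_k=\frac{\pm1}{(x-x_1)(x-x_2)(x-x_3)},\qquad c_p=\pi_{k,p}\Res_{x_p}R_k .$$
The signs are specified below. All freely chosen real numbers are taken linearly independent over ${\mathbb Q}$. They are also taken so that the limit labels of the layer $A_j$ differ from $(-1/2)^j$ by less than $2\%$.

Let $X$ embed in $\R^{\nu-1}$. Choose labels $u_1,\dots,u_\nu$ near $1$, whose lines we call {\em free}. Choose a label $v_*$ near $-1/2$ with $v_*>-u_i-v_*$ for all $i$, and three supporting pairs for each of these $\nu+1$ labels. For the triple $(u_i,v_*,-u_i-v_*)$, let $x_i^*$ be its abscissa, $\Delta_i$ its number $\Delta$, and $\pi_i^*$ the factor of $u_i$. Define a Euclidean norm on $\R^\nu$ by
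$$|\xi|^2=\sum w_i\xi_i^2,\qquad w_i=\frac{|R_{v_*}(x_i^*)|\,\Delta_i}{4\,(\pi_i^*)^2}.$$
Embed $X$ in the hyperplane $\sum w_i\xi_i=0$, and fix an open neighborhood $U\subset\R^\nu$ that retracts onto $X$. Fix $M$ such that $M>2|\xi_i/\pi_{u_i,p}|$ for all $\xi\in X$ and all supporting points $p$ of $u_i$. The data chosen so far determine a constant $C_0$, see the proof of Proposition \ref{cut}.

\begin{lemma}
\label{balls}
The set $\{\max|\xi_i|\le C_0\}\setminus U$ is covered by finitely many open balls $|\xi-\gamma_\alpha|<r_\alpha$ whose closures miss $X$, and such that no function $\xi_i-\gamma_{\alpha i}$ vanishes on $X$.
\end{lemma}

\noindent
{\it Proof.} Let $\xi\notin X$, and let $T$ be large in absolute value with $T\sum w_i\xi_i\ge0$. The point $\gamma=\xi+T(1,\dots,1)$ is strictly closer to $\xi$ than to any point of $X$. It remains to use compactness. \hfill $\Box$
\smallskip

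For each ball choose a {\em test} label $v_\alpha$ and its supporting pairs, within a small distance $\eta$ from $v_*$ and its pairs. The label $v_*$ and its pairs are not used any more. Put
$$v_{\alpha i}=-u_i-v_\alpha,\qquad z_{\alpha\beta}=-v_\alpha-v_\beta\quad(\alpha<\beta).$$
The layer $A_0$ consists of all $u_i$ and $z_{\alpha\beta}$. The layer $A_1$ consists of all $v_\alpha$ and $v_{\alpha i}$, and of three supporting pairs for each label of $A_0$. The layer $A_2$ consists of three supporting pairs for each label of $A_1$.

Let $\theta>0$ be small compared with all these data, and let $\delta$ be a small parameter. We prescribe the following sizes $o_p$:
\begin{itemize}
\item $M\delta\sgn c_p$ at the supporting points of $u_i$;
\item $\theta\delta\sgn c_p$ at the supporting points of $z_{\alpha\beta}$, and $\theta\delta$ for the triples $(z_{\alpha\beta},v_\alpha,v_\beta)$;
\item $-\gamma_{\alpha i}\,\delta/\pi_{u_i,p}$ for the triples $(u_i,v_\alpha,v_{\alpha i})$;
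\item $-r_\alpha^2\delta^2/c_p$ at one supporting point of each $v_\alpha$.
\end{itemize}
For all other triples with zero sum of limit labels, $o_p=0$.

\subsection{The lower layers}
Put $W=200(|A_0|+|A_1|+|A_2|)$, and fix $N\ge100W$ satisfying Lemma \ref{rigid}. Let $D>3$ be an integer, to be fixed in \S\ref{const}. For each $a\in A_2$ choose a small number $h_a$. The layers $A_j$, $3\le j\le D$, consist of three supporting pairs for each label of $A_{j-1}$. For the descendants of $a$, these pairs are chosen among the $14$ numbers
\begin{equation}
\label{prog}
(-1/2)^{j-2}a+ih_a,\qquad 1\le |i|\le 7 .
\end{equation}
This is possible, since every integer of absolute value at most $7$ is a sum of two distinct such indices in at least three ways.

Let $m\to\infty$, and put
$$n=3\cdot2^{m-1}N,\qquad \delta=n^{-1/3}.$$
Replace each limit label $a$ of $A_0,A_1,A_2$ by an integer $n(a+O(\delta))$ that is divisible by $2^D$ and congruent to $1$ modulo $3$. We do this so that the sizes, divided by $n$, take the prescribed values up to $O(1/n)$, and are exactly $0$ where $0$ is prescribed. This is possible because each triple introduces a new label. Replace $h_a$ by the multiple of $3$ nearest to $nh_a$, and keep formula (\ref{prog}).

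For $D<j\le m$, let $A_j$ consist of the three integer supporting pairs nearest to $-a/2$ for each $a\in A_{j-1}$. These labels are within $9$ of $-a/2$. Hence the descendants of a label $b\in A_D$ in the layer $A_j$ are within $18$ of $(-1/2)^{j-D}b$. Therefore $|A_j|\le W$, and the labels of $A_j$ differ from $(-1/2)^jn$ by less than $5\%$. The labels of $A_m$ are close to $\pm1.5N$, and we choose their supporting pairs in the core in the same way. Put $A_{m+1}=S$. The total number $d$ of lines satisfies $m\le d=O(m)$.

From now on we divide the labels by $n$, and $x,y$ by $n^2,n^3$. The triples with prescribed nonzero size are also called {\em triple points}, and $o_p$ denotes their actual size. Such a point is placed at the intersection of its two lower lines. Double and triple points are called {\em special}.

We order the lines by layers. In $A_0$ the free lines come first, and in $A_1$ the test lines come last.

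For each line $k\in A_j$, $1\le j\le m$, we fix a {\em feeding point} $p=(z,k,k')$ with $z\in A_{j-1}$. The sign of $R_k$ is chosen so that
\begin{equation}
\label{feed}
(\mu_k-\mu_{k'})\,R_k(x_p)<0 .
\end{equation}
For a test line, we require this at all the $\nu$ points $(u_i,v_\alpha,v_{\alpha i})$. This is consistent: their abscissas are near $-3/4$, the poles of $R_{v_\alpha}$ are near $-3/16$, and $v_\alpha>v_{\alpha i}$. For the lines of $A_0$ we take the sign $+$.

For the core, fix one triple point $(z,k_0,k')$ with $z\in A_m$, and let $x_0$ be its abscissa. Take the pair $(\tilde g,c)$ from Lemma \ref{stress}, multiplied by $\sgn(\mu_{k_0}-\mu_{k'})$, and define $R_k$ by (\ref{Rk}). Before rescaling, only finitely many pairs $(k_0,x_0)$ occur as $m$ varies.

\begin{lemma}
\label{sep}
There is $\rho>0$ such that the following holds for large $m$. Put $\rho_k=\rho$ for $k\in A_j$ with $j<D$, and $\rho_k=n^{-6}$ for the other lines.

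1. Each triple point consists of three lines of $S$, or of one line of $A_j$ and two lines of $A_{j+1}$. For $j\le 2$ the only such points are those listed in \S\ref{upper} and the supporting points.

2. Two slopes differ by at least $1/n$, and by at least $\rho$ if one of the lines belongs to $A_0\cup\dots\cup A_D$.

3. If the lines $i$ and $l$ meet a line $k$ at different special points, then the abscissas of these points differ by at least $10\max(\rho_i,\rho_l)$.
\end{lemma}

\noindent
{\it Proof.} Among three labels with zero sum, the one of largest absolute value has the sign opposite to the other two. If it lies in $A_m$, the others lie in $S$. If it lies in $A_j$ with $j<m$, the others lie in $A_{j+1},A_{j+3},\dots$ or in $S$. Unless both lie in $A_{j+1}$, their sum is at most $(0.525+0.34)2^{-j}$ in absolute value, which is too small. By linear independence, the only zero sums of three distinct limit labels are those listed in \S\ref{upper}, the supporting triples, and those among the numbers (\ref{prog}) with the same $a$. The last ones hold exactly for the integer labels. With Lemma \ref{rigid}, this gives statement 1. Statement 2 is clear.

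Before rescaling, all abscissas are rational with denominators $O(n)$. This gives statement 3 with the bound $10n^{-6}$. Now let $i\in A_j$, $j<D$. The difference of the abscissas is $|(i-l)(i+k+l)|$, where an extra line counts as the label $0$ up to an error $o(1)$. We must bound $|i+k+l|$ from below. If $k$ and $l$ lie in the layers up to $A_D$, this sum has a nonzero limit. If exactly one of them is lower, it is at most $0.53\cdot2^{-D}$ in absolute value, while the sum of the other two is at least $0.85\cdot 2^{-D}$. If both are lower, then $|k+l|\le1.05\cdot2^{-D}$ and $|i|\ge1.9\cdot2^{-D}$. \hfill $\Box$
\smallskip

In particular, suppose that all lines through a special point lie in the layers up to $A_D$, and that one of them is above $A_D$. Then the distance from this point to all other lines is bounded below by a constant.

\subsection{Constants}
\label{const}
Put
$$E_0=\delta^{0.9},\qquad E_j=\delta^{1.7\cdot1.3^{j-1}}\quad(1\le j\le m+1),\qquad E_j=0\quad(j>m+1).$$
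We write $O_j(B)$ for a quantity bounded by $K_jB$. Here $K_j$ is a constant independent of $m$ if $j<D$, and $K_j=n^{C(j+1)}$ if $j\ge D$. The exponent $C$ may be increased finitely many times. It depends on $W$ and on the core, but not on $D$: it only has to absorb products of $O(j+1)$ distances and slope differences, each bounded below by a fixed power of $1/n$. We fix $D$ so large that $K_j\le E_{j-1}^{-1/100}$ for all $j\ge D$.

Thus the order of choices is: the free lines and $v_*$; the number $M$; the balls; $\eta$; $\theta$; $N$; $D$; and finally $m$.

\section{Fundamental lemma}
\label{fund}

Let $\lambda_1,\lambda_2,\lambda_3$ be affine functions on $\R^2$ with constant sum $t$ and pairwise independent differentials. Let $\partial_1$ be the constant vector field with $\partial_1\lambda_1=0$, $\partial_1\lambda_2=1$, $\partial_1\lambda_3=-1$, and define $\partial_2,\partial_3$ cyclically. In the next lemma, the implied constants and the inverse of the required bound on $E$ are polynomial in the inverse radius of the disc and in the norms of the linear part of $(\lambda_1,\lambda_2)$ and its inverse.

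\begin{lemma}
\label{flem}
Let $\Phi=\lambda_1\lambda_2\lambda_3+G$ on a disc centered at $0$. Suppose that $|\lambda_i(0)|\le E$, that $\|G\|_{C^3}\le E$, and that the second derivatives of $G$ at $0$ are at most $E'$, where $E^2\le E'\le E$ and $E$ is small. If the curve $\Phi=0$ has an oval in the disc, and $\Phi$ has the sign $\epsilon$ just inside it, then
$$\epsilon t\ge-O(E'),\qquad |\partial_iG(0)|\le t^2/4+O(EE'),\qquad G(0)=O(E^3).$$
\end{lemma}

\noindent
{\it Proof.} The function $\epsilon\Phi$ has a positive maximum at a point $p_0$ inside the oval. Since $\partial_i^2(\lambda_1\lambda_2\lambda_3)=-2\lambda_i$, we get $\epsilon\lambda_i(p_0)\ge-O(E)$ for all $i$. The sum of these three numbers is $O(E)$, so $p_0=O(E)$. The second derivatives of $G$ at $p_0$ are therefore $O(E')$, and the same argument gives $\epsilon\lambda_i(p_0)\ge-O(E')$. Summing, we obtain the first inequality.

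At $p_0$ we have $\partial_1G=\lambda_1(\lambda_2-\lambda_3)$. For three numbers of the same sign with sum $t$, this expression is at most $t^2/4$ in absolute value. Also, $\partial_1G(0)=\partial_1G(p_0)+O(EE')$. This gives the second inequality.

Finally, take a ray from $p_0$ along which the cubic part of $\epsilon\lambda_1\lambda_2\lambda_3$ is positive. On this ray $\epsilon\Phi\ge\epsilon\Phi(p_0)-O(E)r^2+c\,r^3$, where $1/c=O(1)$. The ray meets the oval, so $\Phi(p_0)=O(E^3)$. Hence $G(0)=O(E^3)$. \hfill $\Box$

\section{Curves near the arrangement}
\label{near}

\subsection{Coordinates}
Let $L_j$ be the product of the functions $\ell_k$, $k\in A_j$. A curve of degree $d$ that misses the point $(0:1:0)$ is given by a unique polynomial $f(x,y)$ monic in $y$. Successive division defines polynomials $F_j$ and $P_j$:
$$F_{m+1}=f,\qquad F_j=F_{j-1}L_j+P_j,\qquad \deg_yP_j<|A_j|,\qquad F_{-1}=1 .$$
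Here $F_j$ has degree $d_j=|A_0|+\dots+|A_j|$, and $\deg P_j\le d_j$. We have
\begin{equation}
\label{tele}
\frac{F_j}{L_0\cdots L_j}=1+\sum_{i\le j}\frac{P_i}{L_0\cdots L_i}.
\end{equation}
Let ${\mathcal T}$ be the compact set of curves with $\|P_j\|\le E_j$ for all $j$, where the norm is the largest absolute value of a coefficient.

For $k\in A_j$, let $H_k(x)$ be the restriction of $F_{j-1}L_j/\ell_k$ to the line $k$, and put
$$g_k=-P_j|_k/H_k .$$
This rational function is the first-order shift of the line $k$ in the curve $F_j$. For a special point $q\in k$, its {\em disc} is the disc in ${\mathbb C}$ centered at $x_q$ whose radius is the largest $\rho_l$ of the other lines $l$ through $q$. These discs are disjoint by Lemma \ref{sep}.

Outside the discs, $|\ell_l|\ge\mbox{const}\cdot\rho_l^2(1+|x|)$ on $k$ for all $l\neq k$. So the $i$th term of (\ref{tele}) is $O_i(E_i)$ there for $i<j$, and
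\begin{equation}
\label{unit}
F_{j-1}=(1+o(1))\,L_0\cdots L_{j-1}.
\end{equation}
By Rouch\'e's theorem, $H_k$ has one simple real zero $x_q'$ in the disc of each double point $q$ formed with a line of $A_0\cup\dots\cup A_j$. It has two zeros in the disc of each triple point that contains another line of $A_j$, and no other zeros. Thus $g_k$ is the sum of an affine function and of its {\em principal parts} in these discs. At a double point we denote the residue by $\sigma_{k,q}$. If both lines $k,l$ belong to $A_j$, then $x_q'=x_q$ and $\sigma_{l,q}=-\sigma_{k,q}$.

For a triple point $p$ whose highest layer is $A_j$, put
$$t_p=o_p+\sum_{k\ni p,\ k\in A_j}\hat g_k(x_p)/\pi_{k,p},$$
where $\hat g_k$ is $g_k$ minus its principal part at $p$.

\subsection{Local invariants}

\begin{proposition}
\label{local}
1. Let $q$ be a double point whose later line $k$ lies in $A_j$. There is a continuous function $\tilde\sigma_q$ on ${\mathcal T}$ that vanishes only on singular curves and satisfies $\tilde\sigma_q=\sigma_{k,q}+O_j(E_j^2+E_{j+1})$.

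2. Let $p$ be a triple point whose highest layer is $A_j$. The existence of an oval of a given sign $\epsilon$ near $p$ is a locally constant property of nonsingular curves in ${\mathcal T}$. If there is such an oval, then
$$\epsilon t_p\ge-O_j(E_j^2+E_{j+1}),$$
and the principal parts at $p$ of the functions $g_k$ are $O_j(E_j^2+E_{j+2})$ outside their discs.

3. If there is such an oval and $j=0$, then each of these principal parts equals $\sigma/(x-x_p)+o(\delta^2)$ outside the disc, where $|\sigma|\le\Delta\,t_p^2/4+o(\delta^2)$.
\end{proposition}

\noindent
{\it Proof.} 1. At the point $q'\in k$ with abscissa $x_q'$, the function $F_{j-1}L_j$ has a critical point with critical value $0$ and Hessian determinant $-H_k'(x_q')^2$. By (\ref{unit}) and the maximum principle, $1/H_k'(x_q')=O_j(1)$. By Lemma \ref{sep}, in a complex ball of radius $1/K_j$ about $q'$ we have
$$f/(L_{j+1}\cdots L_{m+1})=F_{j-1}L_j+P_j+O_j(E_{j+1}).$$
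So this function has a unique critical point near $q'$. Its critical value is $v=P_j(q')+O_j(E_j^2+E_{j+1})$. We put $\tilde\sigma_q=-v/H_k'(x_q')$.

2, 3. First let $p=(z,k,k')$ with $z\in A_j$ and $k,k'\in A_{j+1}$. Put $L_j'=L_j/\ell_z$ and $L_{j+1}'=L_{j+1}/(\ell_k\ell_{k'})$. In a complex ball of radius $1/K_j$ about $p$, the lines not passing through $p$ are absent and (\ref{unit}) holds. Divide $f$ there by $F_{j-1}L'_jL'_{j+1}L_{j+2}\cdots L_{m+1}$. The quotient is
$$\ell_k\ell_{k'}\Bigl(\ell_z+\frac{P_j}{F_{j-1}L_j'}\Bigr)+\Psi+O_j(E_{j+2}),\qquad \Psi=\frac{P_{j+1}}{F_{j-1}L_j'L_{j+1}'} .$$
The {\em sign of an oval} near $p$ means the sign of this quotient just inside it. In the outer half of the real ball, the curve consists of six arcs close to the lines. So an oval cannot leave the ball during an isotopy.

Write the quotient as $\ell_k\ell_{k'}(\ell_z-g_z(x_p))+\Delta^2G$. The three lines in the first term have size $t_p$. Lemma \ref{flem} applies with $E=O_j(E_j)$ and $E'=O_j(E_j^2+E_{j+1})$, and it gives the inequality for $t_p$.

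The $1$-jets of $\Psi$ and $\Delta^2G$ at $p$ differ by $O_j(E_{j+2})$. On a circle of radius $1/(2K_j)$ about $x_p$ we have
$$g_k=-\frac{\Psi|_k}{\pi_{k,p}(x-x_p)^2}+O_j(E_jE_{j+1}).$$
The principal part of the first term is determined by this $1$-jet. For the jet of $\Delta^2G$, its residue has absolute value $\Delta|\partial_kG(p)|$. So Lemma \ref{flem} gives the remaining claims. For statement 3, note that $E_0^3$, $E_0E_1$ and $E_2$ are $o(\delta^2)$.

Now let all three lines lie in $S$. The corresponding quotient is $\ell_1\ell_2\ell_3+\Psi$ with $\Psi=O_j(E_j)$, and $g_i=-\Psi|_i/(\pi_{i,p}(x-x_p)^2)$. Write it as $\prod(\ell_i-\hat g_i(x_p))+\Delta^2G$. The second derivatives of $G$ vanish at $p$, and the $1$-jets of $\Psi$ and $\Delta^2G$ differ by $O_j(E_j^2)$. We apply Lemma \ref{flem} with $E'=E^2$. \hfill $\Box$

\begin{defin} \rm
A nonsingular curve in ${\mathcal T}$ is {\em admissible} if the following conditions hold.

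a) There is an oval near each triple point. At the supporting points and at the triple points of $S$ it has the sign of $c_p$.

b) At each double point $q$ with later line $k$ we have $\tilde\sigma_qR_k(x_q)>0$. If both lines $k,l$ lie in $S$, we require $\tilde\sigma_q\,(R_k-R_l)(x_q)>0$ instead.
\end{defin}

By Proposition \ref{local}, the admissible curves form a union of connected components of the set of nonsingular curves in ${\mathcal T}$. We define a continuous map $\xi:{\mathcal T}\to\R^\nu$ by
$$\xi_i(f)=g_{u_i}(x_i^*)/\delta .$$

\subsection{Normalization}
Before rescaling, fix an interval $I$ of positive abscissas to the right of all special points of $S$. Choose four lines of $S$ in general position, and mark two points over $I$ on each of them. Let $\Sigma$ be the affine space of polynomials $f$ that vanish at the eight marked points.

By (\ref{unit}), over $I$ every curve of ${\mathcal T}$ has a smooth branch $O_{m+1}(E_{m+1})$-close in the $C^1$-norm to each line of $S$. A projective vector field tangent to our four lines at the marked points is zero. Therefore the map $\G\times\Sigma\to\{\mbox{curves}\}$ is a local diffeomorphism at $(1,f)$ for every $f\in{\mathcal T}\cap\Sigma$.

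\section{Realization}
\label{real}

\begin{proposition}
\label{sect}
For large $m$, there is a continuous family of admissible curves $f_\zeta\in{\mathcal T}\cap\Sigma$, $\zeta\in X$, such that the segment from $\zeta$ to $\xi(f_\zeta)$ lies in $U$. It can be chosen arbitrarily close to a fixed family of curves of the form $F_1L_2\cdots L_{m+1}\in{\mathcal T}$.
\end{proposition}

\noindent
{\it Proof.} We choose $P_0,P_1,\dots$ successively. Let $j\le m$, and suppose that $F_{j-1}$ is nonsingular and that $F_{j-1}L_j$ has only nodes. We can prescribe the affine parts and the residues of the functions $g_k$, $k\in A_j$, arbitrarily, provided that the two residues at a common point of two lines are opposite. Indeed, the polynomials $-g_kH_k$ then agree at these points, so they are the restrictions of a unique $P_j$.

Near a triple point $(z,k,k')$ of nonzero size $t$ we use the model
\begin{equation}
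\label{model}
\lambda_z\lambda_k\lambda_{k'}=s_z\lambda_z+s_k\lambda_k+s_{k'}\lambda_{k'},\qquad s_z,s_k,s_{k'}>0 .
\end{equation}
The residues at the three vertices are proportional to the three numbers $s$. The residue of $g_k$ at the vertex $z\cap k$ is $\sgn(\mu_k-\mu_{k'})\,\Delta\,s_{k'}$.

The cubic (\ref{model}) is nonsingular and has an oval of sign $\sgn t$ if all three numbers $s$ are small compared with $t^2$. The same holds if $s_{k'}<t^2/4$ is fixed and the other two are small enough. In the latter case the oval arises from the digon bounded by the line $\lambda_{k'}=0$ and the hyperbola $\lambda_z\lambda_k=s_{k'}$.

\smallskip
{\it Layer $0$.} Take the affine part $\delta\zeta_i$ for the line $u_i$, and $0$ for the lines $z_{\alpha\beta}$. Take all residues equal to $\pm\tau\delta$ with the admissible signs, where $\tau$ is a sufficiently small constant. Then $P_0=O(\delta)$, and $\xi$ is close to $\zeta$. By the choice of $M$ and $\gamma_\alpha$, all triple points on the lines of $A_0$ get sizes of exact order $\delta$. At the supporting points these sizes have the signs of $c_p$.

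\smallskip
{\it Layers $1\le j\le m$.} For each line $k\in A_j$, we make the residue at the vertex $z\cap k$ of its feeding point much larger than all its other residues. At the vertices of the triangles the signs are as in (\ref{model}), and at the double points they are the admissible ones. By the residue theorem applied to $R_kg_k$, the sizes at the three supporting points satisfy
\begin{equation}
\label{J}
\sum_p c_pt_p=J_k,\qquad J_k=\sum_p c_po_p-\sum R_k\cdot\mbox{(residue of $g_k$)},
\end{equation}
where the last sum is over the poles of $g_k$. This is the only restriction on these sizes, because the affine part of $g_k$ is free. If $k$ is not a test line, then $o_p=0$, and $J_k>0$ by (\ref{feed}).

For $j=1$, all residues are of order $\delta^2$. At each point $p=(u_i,v_\alpha,v_{\alpha i})$, we give the vertex $u_i\cap v_\alpha$ the value $s=(1-\tau)t_p^2/4$, and we take the other two values much smaller. For a test line, (\ref{J}) then shows that $J_{v_\alpha}/\delta^2$ is as close as we wish to
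$$|\zeta-\gamma_\alpha|^2-r_\alpha^2>0,$$
provided that $\eta$, $\tau$ and the remaining residues are small.

In all cases we choose the affine part so that $t_p=\omega_pJ_k/c_p$, where $\omega_p$ are fixed positive numbers with sum $1$. So these sizes have the signs of $c_p$.

For $j=1$ we have $P_1=O(\delta^2)$. After magnification by $1/\delta$, the curve $F_1$ near each triple point on a line of $A_0$ tends to a cubic (\ref{model}) as $m\to\infty$. Thus $F_1$ is nonsingular and has the required ovals and signs. We now fix $m$.

For $j\ge2$, we multiply all the residues by a factor $\tau_j>0$, where $1\gg\tau_2\gg\tau_3\gg\cdots$. Then $F_j$ is a small smoothing of the nodal curve $F_{j-1}L_j$. It keeps the ovals and signs obtained before and acquires the new ones. For $j\ge3$, a line of $A_j$ may have further triple points with lines of $A_{j+1}$. As $\tau_{j-1}\to0$, the function $g_k/\tau_j$ tends to a limit independent of $\zeta$. So for generic $\omega_p$ these points also get nonzero sizes for all $\zeta$.

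\smallskip
{\it The core.} Smooth the curve $F_m\ell_{k_0}$ in the same way, so that the shift of $k_0$ is close to $\tau_{m+1}\tilde g_{k_0}$. Its dominant residue, at the vertex $z\cap k_0$, has the sign required by (\ref{model}). Multiply the result by the equations of the other lines $k\in S$, shifted by $\tau_{m+1}\tilde g_k$. By Lemma \ref{stress}, each triple point of $S$ gets a size with the sign of $c_p$.

We obtain a nodal curve with real nodes. They impose independent conditions on the curves of degree $d$, see \cite{Br}. So we can smooth them by a still smaller perturbation, which cuts off each small triangle as an oval and has the admissible signs at the other nodes.

Finally, a projective transformation close to the identity moves the curve to $\Sigma$. All steps can be made continuously in $\zeta$, and all thresholds are uniform because $X$ is compact. \hfill $\Box$

\section{Confinement}
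\label{conf}

\begin{proposition}
\label{apriori}
For large $m$, every admissible curve in ${\mathcal T}\cap\Sigma$ satisfies $\|P_j\|\le E_j/2$ for all $j$.
\end{proposition}

\noindent
{\it Proof.} Put $\Theta_0=\delta$ and $\Theta_j=E_{j-1}^2+E_{j+1}$ for $j\ge1$. Then $\Theta_j\le2E_j^{1.05}$, so it suffices to prove that $\|P_j\|=O_j(\Theta_j)$.

Let $k\in A_j$, $j\le m$. The function $R_kg_k$ is $O(x^{-2})$ at infinity, so the sum of its residues vanishes:
\begin{equation}
\label{key}
\sum_p c_pt_p+\sum_q R_k(x_q')\,\sigma_{k,q}=\sum_p c_po_p-\sum_{p'}\Res_{p'}(R_kg_k).
\end{equation}
Here $p$ runs over the three supporting points, and $q$ over the double points at which $g_k$ has a pole. The point $p'$ runs over the triple points of $k$ with a line of $A_{j-1}$, and $\Res_{p'}$ is the sum of residues in its disc. By Proposition \ref{local}, the right-hand side is $O_j(\Theta_j)$.

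We go through the lines of $A_j$ from the last to the first. If the other line at $q$ is later than $k$, then $\sigma_{k,q}=O_j(\Theta_j)$ by induction. Every other term on the left is at least $-O_j(\Theta_j)$. This follows from admissibility and Proposition \ref{local}, because $R_k$ has a constant sign on the real segment of each disc involved. Hence each of these terms is $O_j(\Theta_j)$.

The numbers $1/c_p$ and $1/R_k(x_q')$ are $O_j(1)$. So all principal parts of $g_k$, and its values at the supporting points, are $O_j(\Theta_j)$. Therefore the same is true for its affine part. The induction has at most $W$ steps, so the loss in constants is absorbed in $K_j$.

For $j=m+1$, we add the identities for all $k\in S$. A triple point of $S$ contributes $c_pt_p+O_j(\Theta_j)$. A double point of two lines of $S$ contributes $(R_k-R_l)(x_q)\sigma_{k,q}$. A double point with a higher line contributes $R_k(x_q')\sigma_{k,q}$. The other triple points contribute $O_j(\Theta_j)$.

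Before rescaling, the $R_k$ belong to a finite set of rational functions, and the double points with higher lines belong to a fixed discrete set. The discs of these points either shrink or recede to infinity. So by Lemma \ref{stress} the coefficients have the admissible signs, and their inverses are $O_j(1)$. As before, all principal parts and all $t_p$ are $O_j(\Theta_j)$.

By Lemma \ref{rigid}, the affine parts of the $g_k$ form a projective motion up to $O_j(\Theta_j)$. Since $f\in\Sigma$, the functions $g_k$ vanish at the marked points. Hence this projective motion is also $O_j(\Theta_j)$.

In all cases we have bounded $P_j|_k=-g_kH_k$ on the circle $|x|=100$ for all $k\in A_j$. Lagrange interpolation in $y$ and Cauchy's inequalities in $x$ give $\|P_j\|=O_j(\Theta_j)$. \hfill $\Box$

\begin{proposition}
\label{cut}
For large $m$, every admissible curve $f$ satisfies $\xi(f)\in U$.
\end{proposition}

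\noindent
{\it Proof.} Apply (\ref{key}) to the lines $z_{\alpha\beta}$, which are the last in $A_0$. The right-hand sides are $O(\theta\delta)$, and the error terms $E_0^2+E_1$ are $o(\delta)$. So the residues and the affine parts of their shifts are $O(\theta\delta)+o(\delta)$, with constants independent of $\theta$. In particular, $t_p=O(\theta\delta)+o(\delta)$ at the points $(z_{\alpha\beta},v_\alpha,v_\beta)$.

Next apply (\ref{key}) to the free lines. For small $\theta$, their double points with the lines $z_{\alpha\beta}$ contribute at most $\delta$ in total. All poles of $g_{u_i}$ lie near $x=-3$. We obtain
$$|g_{u_i}(x)|\le C_0\delta\quad\mbox{for } |x-x_i^*|\le1,$$
where $C_0$ depends only on the free lines, their supporting pairs, and $M$. This is the constant used in Lemma \ref{balls}. It follows that $|\xi_i|\le C_0$. At the point $p=(u_i,v_\alpha,v_{\alpha i})$ we get
$$t_p=\frac{\delta}{\pi_{u_i,p}}\bigl(\xi_i-\gamma_{\alpha i}+O(\eta)+o(1)\bigr),$$
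where the constant in $O(\eta)$ does not depend on the test lines.

Finally, apply (\ref{key}) to a test line $v_\alpha$. It has no double points with later lines of $A_1$, because any two test lines meet at a triple point. Since $E_1^2+E_2=o(\delta^2)$, the left-hand side is at least $-o(\delta^2)$. The first sum on the right is $-r_\alpha^2\delta^2+o(\delta^2)$. By statement 3 of Proposition \ref{local},
$$r_\alpha^2\delta^2\le\sum_{p'}|R_{v_\alpha}(x_{p'})|\,\Delta_{p'}\,t_{p'}^2/4+o(\delta^2).$$
The points $(z_{\alpha\beta},v_\alpha,v_\beta)$ contribute $O(\theta^2\delta^2)$. By the definition of $w_i$, the remaining $\nu$ points contribute $\delta^2$ times a number that is as close as we wish to $|\xi-\gamma_\alpha|^2$ when $\eta$ is small.

The balls of Lemma \ref{balls} still form a cover after their radii are slightly decreased. For small $\eta$ and $\theta$ and large $m$, the point $\xi(f)$ lies in none of these smaller balls. Hence it lies in $U$. \hfill $\Box$

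\section{Proof of Theorem \ref{main}}
\label{final}

\begin{lemma}
\label{proper}
Let $m$ be large. Suppose that $f_i\to f$ and $\phi_if_i\to f'$, where $\phi_i\in\G$, and each of the curves $f,f'$ is nonsingular or belongs to ${\mathcal T}$. Then the sequence $\phi_i$ has a convergent subsequence.
\end{lemma}

\noindent
{\it Proof.} First we show that the curves of ${\mathcal T}$ have no points of multiplicity $\ge d/3$. Put $j=[\sqrt m]$. The difference between $f$ and $F_jL_{j+1}\cdots L_{m+1}$ is $O_{m+1}(E_{j+1})$, which is less than $n^{-C'd}$ for any fixed $C'$ and large $m$.

Restrict both forms to a line through $(0:1:0)$, normalizing the other two homogeneous coordinates to have norm $1$. By Lemma \ref{sep}, a disc of radius $n^{-20}$ contains at most three roots of $L_{j+1}\cdots L_{m+1}$. Some concentric circle in this disc stays at distance at least $n^{-21}$ from all roots of the product. By Rouch\'e's theorem, any root of $f$ has multiplicity at most $d_j+3<d/3$.

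The rest is the standard stability argument, cf. \cite{MFK}. Suppose that $\phi_i$ diverges. By the singular value decomposition, we may assume that $\phi_i$ acts by a diagonal matrix of determinant $1$, and that the directions of the logarithms of these matrices converge to a vector $r\neq0$. By the bound on multiplicities, $f$ contains a monomial of positive $r$-weight, and $f'$ contains one of negative $r$-weight. The ratio of the coefficients of these two monomials in $\phi_if_i$ then tends to infinity. This contradicts the convergence to $f'$. \hfill $\Box$

\begin{lemma}
\label{nosym}
Let $m$ be large, and let $f_0=F_1L_2\cdots L_{m+1}$ belong to ${\mathcal T}$. If $\phi\in\G$ and $\phi f_0\in{\mathcal T}\cap\Sigma$, then $\phi=1$.
\end{lemma}

\noindent
{\it Proof.} In this proof ``close'' means $O_{m+1}(E_{m+1})$-close. Over $I$, the curve $\phi f_0$ has a branch close to each line of $S$. At most $2W$ of these branches lie on the image of $F_1$, and the others are images of lines of the arrangement. So for all labels $a$ of $S$, with at most $2W+4$ exceptions, there is a label $b(a)$ such that $\phi$ takes the line $b(a)$ close to the line $a$.

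Choose four positive such labels $a$. Their lines are in general position, hence so are the lines $b(a)$. Let $\psi\in\G$ take these four lines $b(a)$ exactly to the lines $a$. Then $\psi$ is rational of height $n^{O(1)}$, and it is close to $\phi$. Distinct rational lines of height $n^{O(1)}$ cannot be close. Therefore $\psi$ takes $b(a)$ to $a$ for all non-exceptional $a$.

The labelled lines are points of a cuspidal cubic in the dual plane. By Bezout's theorem, $\psi$ preserves this cubic, so $b(a)=ca$ for a constant $c$. Consider the labels before rescaling.
\begin{itemize}
\item If $c$ is not an integer, then $ca$ is an integer for at most about half of the labels $a$.
\item If $c=-1$, then $ca$ has the wrong residue modulo $3$.
\item If $|c|\ge2$, then the labels $ca$ with $|a|>N/2$ lie in at most three layers outside the core. These layers contain at most $3W$ labels, while we need at least $N/3-2W-10$.
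\end{itemize}
Since $N\ge100W$, we get $c=1$. Thus $\phi$ is close to the identity.

So $\phi$ takes each of the four lines with marked points to the branch of $\phi f_0$ that passes through these marked points. Hence it fixes these four lines, and $\phi=1$. \hfill $\Box$
\medskip

\noindent
{\it Proof of Theorem \ref{main}.} Fix a large $m$. The set of nonsingular curves in ${\mathcal T}\cap\Sigma$ is semialgebraic, so it has finitely many components. Hence one component $Z$ contains families $f_\zeta$ from Proposition \ref{sect} that are arbitrarily close to the limit family. In particular, the closure of $Z$ contains a curve $f_0$ as in Lemma \ref{nosym}.

All curves of $Z$ are admissible. By Proposition \ref{apriori}, $Z$ lies in the interior of ${\mathcal T}$. So it is open in $\Sigma$, and it is closed in the set of nonsingular curves.

The map $\G\times Z\to\{\mbox{nonsingular curves}\}$ is a local homeomorphism. Its image is open and connected, and it is closed by Lemma \ref{proper} and the compactness of ${\mathcal T}$. So the image is a rigid isotopy class.

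Let $Z'\subset Z$ be the set of curves $f$ such that $\phi f\in Z$ for some $\phi\ne1$. It is open, because our map is a local homeomorphism. It is closed in $Z$ by Lemma \ref{proper} and local injectivity. Suppose that $Z'=Z$, and take $f_i\to f_0$ and $\phi_i\ne1$ with $\phi_if_i\in Z$. By Lemmas \ref{proper} and \ref{nosym}, a subsequence of $\phi_i$ tends to $1$. This contradicts local injectivity at $(1,f_0)$. Hence $Z'$ is empty, and the rigid isotopy class is homeomorphic to $\G\times Z$.

By Proposition \ref{cut}, $\xi$ maps $Z$ to $U$. Composing it with the retraction $U\to X$, we get a map $Z\to X$. By Proposition \ref{sect}, the composition of $\zeta\mapsto f_\zeta$ with this map is homotopic to the identity. Finally, $d\ge m$, so we obtain infinitely many degrees. \hfill $\Box$

\section{A few problems}

{\bf 1.} Is the space $Z$ homotopy equivalent to $X$ for a suitable choice of the balls? For this one needs to study the fibers of the map $\xi$.
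\medskip

{\bf 2.} Does Theorem \ref{main} hold for curves with the maximal number of ovals? What happens for curves with only one real component? Our estimates use the small ovals in an essential way.
\medskip

{\bf 3.} Find the lowest degree in which the quotient of a rigid isotopy class by $\G$ has odd torsion in its second homology group.

\end{document}
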